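# AND requires $n^{1+\varepsilon}$ gates in depth-two MOD$_6$ circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every depth-two circuit of MOD$_6$ gates computing AND$_n$ has at least $n^{1+\varepsilon}$ gates, for an absolute constant $\varepsilon>0$. Accepting sets and wiring are arbitrary, and no symmetry is assumed. The best previous gate bound was linear. The method also shows that matching vector families in $\mathbb Z_m^r$ have size at most $2^{r^{1-c(m)}}$.

## 1. Introduction

A MOD$_m$ gate tests whether the sum of its inputs modulo $m$ lies in an accepting set, which may vary from gate to gate. Whether constant-depth circuits of such gates compute AND in polynomial size is a question going back to Barrington, Straubing and Thérien [BST]. It is open even for depth two and $m=6$.

**Previous results.**

- Thérien [T] proved that $\Omega(n)$ gates are necessary.
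- Chattopadhyay, Goyal, Pudlák and Thérien [CGPT] proved slightly superlinear bounds on wires.
- Size $2^{O(\sqrt n\log n)}$ suffices in depth two for $m=6$ [BBR, IKK].
- Pago [P] proved a matching lower bound for fully symmetric circuits. He notes that without symmetry no superlinear gate bound is known, even in this "most restricted open case".

Exponential bounds are known for a prime top modulus [BST, GT] and, recently, for other target functions [X1].

**New results.** Our main theorem passes the linear barrier for unrestricted circuits.

**Theorem A.** There is $\varepsilon>0$ such that, for all large $n$, every depth-two MOD$_6$ circuit computing AND$_n$ has at least $n^{1+\varepsilon}$ gates.

A *matching vector family* of size $N$ consists of pairs $(u_i,v_i)\in\mathbb Z_m^r\times\mathbb Z_m^r$, $i\le N$, with $\langle u_i,v_j\rangle=0$ exactly when $i=j$.

**Theorem B.** For every $m$ there is $c>0$ such that, for large $r$, every matching vector family in $\mathbb Z_m^r$ has size at most $2^{r^{1-c}}$.

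To my knowledge, the best previous general bound was $2^{O_m(r/\log r)}$ [BDL, GGMT]. Stronger bounds were known for the special class of 3-restricted families [X2].

An elementary argument also gives a polynomial gain for wires, for every modulus.

**Theorem C.** For every $m\ge2$, depth-two MOD$_m$ circuits for AND$_n$ have $\Omega_m(n^{1+1/(m-1)})$ wires.

These results fall short of the conjectured superpolynomial bound. The exponent in Theorem A is small, and I have not optimised it.

### Reformulation

An *$s$-term sum* is a function
$$F(x)=\sum_{j=1}^s G_j(\ell_j(x)),$$
where each $\ell_j:\mathbb Z_6^n\to\mathbb Z_6$ is linear and each $G_j:\mathbb Z_6\to\mathbb Z_6$ is arbitrary. We call the indices $j$ *gates*. Write
$$f=F\bmod 2,\qquad g=F\bmod 3,\qquad \chi_j=(-1)^{\ell_j}\in\mathbb F_3 .$$

In a circuit with $s$ gates, the sum entering the top gate is an $s$-term sum, with one term accounting for direct input wires. Substituting $1-x_i$ for $x_i$ and subtracting a constant reduces Theorem A to the following statement.

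**Theorem A′.** If $n$ is large and $s\le n^{1+\varepsilon}$, every $s$-term sum with $F(0)=0$ has another zero in $\{0,1\}^n$.

### Outline

Zeros of $f$ are plentiful (§2). If none of the nontrivial ones is a zero of $g$, then $F$ is biased. Bias forces the ninth-order differences of $g$ to vanish on a large product set (§3).

That set may be far from $0$, and the Boolean cube is not invariant under translations modulo 6. Sections 4–6 transfer the vanishing to $0$. This gives a 17-dimensional cube through $0$ on which $f=0$ and $g$ has degree at most 8. Such a cube contains a second zero of $F$.

### Tools and notation

Logarithms are binary, and $e_m(t)=e^{2\pi i t/m}$. For a multilinear form $T$ on finite modules $V_1,\dots,V_k$, put
$$\operatorname{bias}T=\Pr_{x_2,\dots,x_k}[T(\cdot,x_2,\dots,x_k)=0].$$
This equals the average of $e_m(T)$, so it does not depend on which argument is singled out. In particular, restricting to submodules cannot decrease it.

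We use four published results.

1. **Balog–Szemerédi–Gowers** [TV]. A set $B$ with additive energy at least $|B|^3/K$ has a subset of size at least $(2K)^{-O(1)}|B|$ with doubling at most $(2K)^{O(1)}$.
2. **Polynomial Freiman–Ruzsa** [GGMT]. In an abelian group of torsion $m$, a set $A$ with $|A+A|\le K|A|$ is covered by $(2K)^{O_m(1)}$ cosets of a subgroup of size at most $|A|$.
3. **Slice rank versus analytic rank** [CM]. A trilinear form over $\mathbb F_3$ of bias $3^{-a}$ vanishes on a product of subspaces of total codimension $O(a)$.
4. **Base packing** [E]. If every $q$-dimensional subspace of a linear code has support of size at least $Dq$, for all $q$, then the code has $D$ disjoint information sets.

A *measure* is an element of the group algebra $\mathbb F_3[\mathbb Z_6^n]$. It is *balanced* if its coefficients sum to zero. Products of measures are convolutions, and $\mathbb F_3$-valued functions extend linearly to measures. Vectors on a subset of the coordinates are extended by zero.

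## 2. Zeros modulo one prime

The first lemma is an uncertainty principle in the style of [BST]. Let $(\mathbb F,\zeta)$ be $(\mathbb F_3,-1)$ or $(\mathbb F_4,\omega)$, where $\omega$ has order 3. The *weight* of $h:\{0,1\}^N\to\mathbb F$ is the least value of $\sum_l2^{\deg P_l}$ over representations
$$h=\sum_l\zeta^{w_l\cdot x}P_l(x)$$
with $P_l$ multilinear. Weight is subadditive and submultiplicative. Any function of one linear form modulo 6 has weight at most 8.

**Lemma 1.** A nonzero function of weight $W$ is nonzero on at least a fraction $W^{-4}$ of the cube.

*Proof.* Induct on $N$, the case $N=0$ being trivial. Let $h_0,h_1$ be the restrictions to $x_N=0,1$. If both are nonzero, apply induction to both.

Otherwise choose $a$ so that the terms with $\zeta^{w_{l,N}}=\zeta^a$ carry at least a third of the weight. The nonzero restriction is a scalar multiple of $h_0-\zeta^{-a}h_1$. In this difference the chosen terms vanish or drop in degree, so its weight is at most $5W/6$. Finally, $\frac12(6/5)^4>1$. ∎

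**Corollary 2.** Consider $q$ homogeneous linear equations modulo 6 and $q'$ equations $F_i(x)\equiv0\pmod 2$, where each $F_i$ is an $s$-term sum with $F_i(0)$ even. They have a common nonzero solution in $\{0,1\}^N$ if $N>C(q+q'\log 2s)$, for an absolute constant $C$.

*Proof.* Over $\mathbb F_4$, the indicator of the solution set has weight at most $8^q(1+8s)^{q'}$. It is nonzero at $0$. Apply Lemma 1. ∎

## 3. From bias to product sets

Constants in this section may depend on $m$ and $k$.

### 3.1 Flattening

For a probability distribution $\mu$, put $h(\mu)=-\log\sum_x\mu(x)^2$. For even $t$, let $\mu^{(t)}$ be the law of a sum of $t/2$ independent samples minus $t/2$ further independent samples. The next proof uses the $\ell^2$-flattening idea of Bourgain and Gamburd [BG], applied to all quotients at once.

**Lemma 3.** Let $V$ be a finite abelian group of torsion $m$, and let $0<\kappa\le1/2$. Suppose $\mu(x+W)\le[V:W]^{-\kappa}$ for every coset of every subgroup $W$. Then some even $t\le\kappa^{-O(1)}$ satisfies
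$$h(\mu^{(t)})\ge(1-\kappa)\log|V|-t .$$

*Proof.* We first record a standard inverse statement. For any distribution $\nu$, with $\Delta=h(\nu^{(2)})-h(\nu)\ge0$, there is a coset $x+W$ with
$$\log|W|\le h(\nu)+C(\Delta+1),\qquad \nu(x+W)\ge2^{-C(\Delta+1)}. \tag{1}$$
To see this, put $p=\|\nu\|_2^2$ and $K=2^\Delta$. The energy $E(u)=\|u*u\|_2^2$ is the fourth power of a norm, and $E(u)\le\|u\|_1^2\|u\|_2^2$. We have $E(\nu)=p/K$.

The parts of $\nu$ where $\nu>256Kp$ and where $\nu<p/(256K)$ each have energy at most $p/(256K)$. The remaining part therefore has energy at least $p/(16K)$. Its support has size at most $256K/p$ and additive energy at least $(2K)^{-O(1)}p^{-3}$. Tools 1 and 2 now give (1), with some $C\ge1$.

Say that a distribution on $V$ has property $P(a,b)$ if its image in every quotient $Q$ satisfies $h\ge a\log|Q|-b$. Thus $\mu$ has $P(\kappa,0)$.

Suppose a distribution has $P(a,b)$, with $a\le1$. Let $\nu$ be its image in $Q$, and put $q=\log|Q|$. Applying $P(a,b)$ to $Q/W$, with $W$ from (1), gives
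$$a(q-h(\nu))-b\le3C(\Delta+1).$$
Together with $h(\nu)\ge aq-b$, this yields
$$h(\nu^{(2)})\ge\Big(a+\frac{a(1-a)}{3C}\Big)q-(2b+1).$$
After $l=O(\log(1/\kappa))$ doublings, we have $a\ge1-\kappa$ and $b<2^l$. Take $t=2^l$. ∎

Write $\langle x_1,\dots,x_k\rangle=\sum_{j\le r}\prod_i x_{i,j}$. For $k=2$, the next statement is a power-saving form of the approximate duality used in [BDL].

**Proposition 4.** There is $c=c(m,k)>0$ such that the following holds for every fixed $B$ and all large $r$. Let $Y_i$ be finite sets and $\alpha_i:Y_i\to\mathbb Z_m^r$ be maps with
$$\big|\mathbb E\,e_m(\langle\alpha_1(y_1),\dots,\alpha_k(y_k)\rangle)\big|\ge r^{-B}.$$
Then there are sets $U_i\subseteq Y_i$ of density at least $2^{-r^{1-c}}$ and subgroups $V_i\le\mathbb Z_m^r$ such that:

- each $\alpha_i(U_i)$ lies in a coset of $V_i$;
- the form $T=\langle\cdot,\dots,\cdot\rangle$ has bias at least $2^{-r^{1-c}}$ on $\prod V_i$.

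*Proof.* Put $\beta=r^{-B}$ and $\kappa=r^{-2c}$. Given $Y'\subseteq Y_i$, choose a coset $x+V$ maximising $|U|\,|V|^{-\kappa}$, where $U=Y'\cap\alpha_i^{-1}(x+V)$. Then $|U|\ge m^{-\kappa r}|Y'|$. For uniform $y\in U$, the law of $\alpha_i(y)-x$ satisfies the hypothesis of Lemma 3 on $V$.

Remove such pieces from each $Y_i$ until less than a fraction $\beta/(2k)$ remains. On some product of pieces $\prod U_i$, the average has modulus at least $\beta/2$.

Let $X_i\in V_i$ be the corresponding $t$-fold signed sums, with $t$ from Lemma 3. Hölder's inequality, applied in each argument in turn, gives
$$\mathbb E\,e_m(T(X_1,\dots,X_k))\ge(\beta/2)^{t^k}.$$
Let $w_i$ be the density of $X_i$ relative to the uniform distribution on $V_i$, so that $\mathbb Ew_i^2\le2^tm^{\kappa r}$. Write $x=(x_2,\dots,x_k)$ and $w(x)=\prod_{i\ge2}w_i(x_i)$. By Cauchy–Schwarz,
$$(\beta/2)^{2t^k}\le\mathbb Ew_1^2\cdot\mathbb E_{x,x'}\,w(x)w(x')\mathbf 1[T(\cdot,x)=T(\cdot,x')]\le\prod_i\mathbb Ew_i^2\cdot\max_\phi\Pr_x[T(\cdot,x)=\phi].$$
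By linearity in $x_k$, the maximum is attained at $\phi=0$. Since $t\le r^{O(c)}$, a small enough $c$ gives all the claims. ∎

*Proof of Theorem B.* We repeatedly shrink the index set $I$, for as long as $|I|\ge2m$. Let $A=(\langle u_i,v_j\rangle)_{i,j\in I}$, and let $m'$ be the largest divisor of $m$ dividing all its entries.

Only a fraction $1/|I|$ of the entries vanish. Fourier inversion on $m'\mathbb Z_m$ gives $a$ with $am'\not\equiv0\pmod m$ and $|\mathbb E\,e_m(aA_{ij})|\ge1/(2m)$. Choose a prime $p$ such that $e=v_p(m')$ satisfies $v_p(a)+e<v_p(m)$. The matrix $A'=A/p^e\bmod p$ has rank $\rho\le r$, because subgroups of $\mathbb Z_m^r$ are generated by $r$ elements.

If $\rho\le2$, keep only the indices of the most frequent row of $A'$. Since the diagonal is zero, $A'$ becomes zero and $m'$ increases.

Otherwise apply Proposition 4 to the vectors $au_i$ and $v_j$. Restrict the second set to a most popular coset of the annihilator of $V_1$ in $V_2$. This gives $U,U'\subseteq I$ of density at least $2^{-2r^{1-c}}$ with
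$$a\langle u_i-u_{i'},v_j-v_{j'}\rangle=0\qquad(i,i'\in U,\ j,j'\in U').$$
Thus $A'_{U\times U'}$ has rank at most 2. The Frobenius rank inequality gives
$$\operatorname{rk}A'_{U\times I}+\operatorname{rk}A'_{I\times U'}\le\rho+2 .$$
Replacing $I$ by one of $U,U'$ therefore at least halves $\rho-2$. This rank-reduction scheme follows [BDL].

There are boundedly many pairs $(p,e)$, so the process ends after $O(\log r)$ steps. Hence $N\le2^{O(r^{1-c}\log r)}$. Decrease $c$ to finish. ∎

### 3.2 Forms of small tensor rank

In this subsection all forms are over $\mathbb F_3$. A form has tensor rank at most $r$ if it is a sum of $r$ products of linear forms, with one factor for each argument.

**Lemma 5.** Let $T$ be $k$-linear, $k\ge3$, of tensor rank at most $r$. Suppose the forms $T(x_1,x_2,\cdot)$ span a space of dimension at most $d$, where $d\ge1$. Then $T$ vanishes on a product of subspaces of total codimension at most $2\sqrt{dr}$.

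*Proof.* For $W\le V_1$, let $M(W)$ be the span of the forms $T(x_1,x_2,\cdot)$ with $x_1\in W$. Put $\sigma=\sqrt{r/d}$ and choose $W$ maximising $\dim W-\sigma\dim M(W)$. Then $\operatorname{codim}W\le\sigma d$, and
$$\dim(W/W')\ge\sigma\dim\big(M(W)/M(W')\big)\quad\text{for all }W'\le W. \tag{2}$$

Enumerate $V_3\times\dots\times V_{k-1}$ as $y^1,y^2,\dots$ (a single point if $k=3$). Taking $x_1\in W$, $x_2\in V_2$ and $l\le i$, define:

- $L_i\le V_k^*$, the span of the linear forms $T(x_1,x_2,y^l,\cdot)$;
- $R_i\le V_2^*\otimes L_i$, the span of the bilinear forms $T(x_1,\cdot,y^l,\cdot)$.

The tensor rank bound gives $\dim R_i\le r$.

Let $W'=\{x_1\in W:T(x_1,\cdot,y^i,\cdot)\in V_2^*\otimes L_{i-1}\}$. Then $\dim(R_i/R_{i-1})\ge\dim(W/W')$. Evaluation at $y^i$ maps $M(W)/M(W')$ onto $L_i/L_{i-1}$. By (2),
$$\dim(R_i/R_{i-1})\ge\sigma\dim(L_i/L_{i-1}).$$
So the final space $L$ has dimension at most $r/\sigma$. Restrict $x_1$ to $W$ and $x_k$ to $L^\perp$. ∎

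**Lemma 6.** For every $k\ge2$ and $c>0$ there is $c'>0$ such that, for large $r$, every $k$-linear form of tensor rank at most $r$ and bias at least $2^{-r^{1-c}}$ vanishes on a product of subspaces of total codimension at most $r^{1-c'}$.

*Proof.* Assume $c<1$. For $k=2$ the bias is $3^{-\operatorname{rank}}$, so the claim is immediate. For $k\ge3$, let $c_1\le c/2$ work for the pair $(k-1,c/2)$. Put $q=r^{1-c_1}$ and $\sigma=r^{c_1/2}$.

Fix a decomposition of $T$ into $r$ products. Let $\mathcal P$ be the span of the $r$ partial products in $x_3,\dots,x_k$. Replace $V_3,\dots,V_k$ by subspaces minimising
$$\dim(\mathcal P\text{ restricted to their product})+\sigma\cdot(\text{total codimension}).$$
This costs codimension at most $r/\sigma$ and does not decrease the bias. Any further restriction of total codimension $q$ now kills at most $\sigma q$ dimensions of $\mathcal P$.

Put $\beta=2^{-r^{1-c}-1}$. For at least a fraction $\beta$ of the vectors $x_2$, the form obtained by fixing $x_2$ has bias at least $\beta$. By induction it vanishes after a restriction of total codimension $q$. For these $x_2$, the map $x_1\mapsto T(x_1,x_2,\cdot)\in\mathcal P$ therefore has rank at most $(\sigma+1)q$.

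Regard $T$ as a trilinear form on $V_1\times V_2\times\mathcal P^*$. Its bias is at least $\beta\,3^{-(\sigma+1)q}$. By Tool 3, after restricting $V_1,V_2$ by total codimension $d=O(r^{1-c_1/2})$, the forms $T(x_1,x_2,\cdot)$ span at most $d$ dimensions. Apply Lemma 5. ∎

**Corollary 7.** There is an absolute $c_0\in(0,1)$ such that the following holds for fixed $B$ and large $r$. Let $F$ be an $s$-term sum with $6^9s\le r$. Let $Y_1,\dots,Y_9$ be sets of Boolean vectors on disjoint sets of coordinates. Suppose $3\nmid a$ and
$$|\mathbb E\,e_6(aF(y_1+\dots+y_9))|\ge r^{-B}.$$
Then there are $U_i\subseteq Y_i$ of density at least $2^{-r^{1-c_0}}$ such that $g(\xi_1\cdots\xi_9)=0$ for all balanced measures $\xi_i$ supported on $U_i$.

*Proof.* Expand each $G_j$ according to the nine values $\ell_j(y_i)$. This writes $aF$ as $\langle\alpha_1(y_1),\dots,\alpha_9(y_9)\rangle$ in dimension $r$. Apply Proposition 4, reduce modulo 3, and apply Lemma 6. Shrink each $U_i$ to the preimage of a most popular coset of the resulting subspace. For balanced $\xi_i$ on this set, $\alpha_i(\xi_i)\bmod3$ lies in that subspace. ∎

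## 4. Characters remain almost independent on dense sets

Let $S$ be a set of characters $G\to\{\pm1\}\subset\mathbb F_3$ of a finite $\mathbb F_2$-space $G$. For $\lambda\ge1$, call $S$ *$\lambda$-stable* if it has at least $|S|-\lambda q$ distinct restrictions to every subspace of codimension $q$.

**Lemma 8.** Let $S$ be $\lambda$-stable with $|S|\le r$. Let $U\subseteq G$ have density at least $2^{-K}$, where $1\le K\le r$. The space $N$ of functions in $\operatorname{span}_{\mathbb F_3}S$ that vanish on $U$ satisfies
$$\dim N=O(\lambda r^{3/4}K^{1/4}\log 2r).$$

The proof combines Croot–Sisask sampling [CS] with the replace-one argument from learning theory [BE].

*Proof.* For subspaces of $\operatorname{span}S$, put
$$e(A,M)=\dim(A+M)-\dim M,\qquad d(A,M)=e(A,M)+e(M,A).$$
The function $d$ is a metric, and $d(A,M)=2e(A,M)+\dim M-\dim A$. Both functions are submodular in $M$.

For any submodular $\Phi$, intersecting a subspace with a minimiser of $\Phi$ does not increase $\Phi$. In particular, $\Phi$ has a unique smallest minimiser.

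**Step 1: a subspace that depends little on the sample.** Let $w=\lceil(r/K)^{1/4}\rceil$ and $t=w^3$. Write $\tau_a\phi=\phi(\cdot+a)$. For $z\in G^t$ and an integer $\theta\ge1$, let $M_{z,\theta}$ be the smallest minimiser of
$$\Phi_{z,\theta}(M)=\sum_{l=1}^te(\tau_{z_l}N,M)+\theta\dim M .$$
Then $M_{z,\theta}\subseteq\sum_l\tau_{z_l}N$. Comparison with the whole space shows that the minimum is at most $\theta r$.

For uniform $z\in U^t$, define
$$L(\theta)=\mathbb E\sum_le(\tau_{z_l}N,M_{z,\theta})\le\theta r,\qquad \bar m(\theta)=\mathbb E\dim M_{z,\theta}.$$

If $\tilde z$ differs from $z$ in one entry, then $\Phi_{\tilde z,\theta+1}-\Phi_{z,\theta}$ is nondecreasing in $M$. Hence $M_{\tilde z,\theta+1}\subseteq M_{z,\theta}$. Taking the new entry to be an independent uniform $u\in U$ gives
$$\mathbb E\,e(\tau_uN,M_{z,\theta})\le L(\theta+1)/t .$$
For independent $z,z'\in U^t$, it follows that
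$$\mathbb E\big[\Phi_{z',\theta}(M_{z,\theta})-\min\Phi_{z',\theta}\big]\le L(\theta+1)-L(\theta).$$

For $\theta>w$ we have $\Phi_{z',\theta}=\Phi_{z',\theta-w}+w\dim$. So intersecting any $M$ with $M_{z',\theta-w}$ lowers $\Phi_{z',\theta}$ by at least $w\,e(M,M_{z',\theta-w})$. Therefore
$$\mathbb E\,d(M_{z,\theta},M_{z',\theta-w})\le\tfrac2w\big(L(\theta+1)-L(\theta)\big)+\bar m(\theta-w)-\bar m(\theta).$$
Summed over $w<\theta\le w+w^2$, the right side telescopes to at most $7wr$.

We can thus fix $\theta\le2w^2$ and a subspace $M_0$ such that at least half of all $z\in U^t$ satisfy
$$d(M_{z,\theta},M_0)\le\delta:=14r/w .$$
Call these tuples good.

**Step 2: approximate invariance.** By averaging, there is $z\in G^t$ for which
$$A=\{a:(z_1+a,\dots,z_t+a)\text{ is good}\}$$
has density at least $2^{-K'}$, where $K'=tK+1$. Put $M=M_{z,\theta}$. Translating $z$ by $a$ replaces $M$ by $\tau_aM$. Hence:

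- $M$ vanishes on $A$;
- $\dim M\ge\dim N-\theta r/t\ge\dim N-2r/w$;
- $d(\tau_{a+a'}M,M)\le2\delta$ for all $a,a'\in A$.

**Step 3: exact invariance.** Choose a coset of a subspace $H$ maximising $(2/3)^{\operatorname{codim}H}$ times the density of $A$ in that coset. Let $A'$ be the part of $A$ in it. Then $\operatorname{codim}H\le2K'$. Every character nontrivial on $H$ takes each value on at most $3/4$ of $A'$.

Such a character is $-1$ at $a+a'$ with probability at least $3/8$, for random $a,a'\in A'$. So some $b=O(\log 2r)$ of these sums generate a group $H_0\le H$ that separates any two members of $S$ that differ on $H$. Each element of $H_0$ moves $M$ by at most $2b\delta$.

The smallest minimiser $M^*$ of $\sum_{h\in H_0}d(\tau_hM,\cdot)$ is $H_0$-invariant. Comparing it with $M$ gives $d(M^*,M)\le2b\delta$.

**Step 4: stability.** At most $4\lambda K'$ members of $S$ share their restriction to $H$ with another member. The space $M^*$ splits into eigenspaces of $H_0$. It therefore contains a set $J\subseteq S$ with $|J|\ge\dim M^*-4\lambda K'$.

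A subspace of codimension at most $2b\delta$ in $\operatorname{span}J$ vanishes on $A$. So the characters in $J$ take at most $3^{2b\delta}$ joint values on $A$. Their common kernel consequently has codimension at most $K'+4b\delta$. Stability gives $|J|\le1+\lambda(K'+4b\delta)$.

Altogether $\dim N=O(\lambda(K'+b\delta))$, which is the stated bound. ∎

## 5. Regular linear systems on the cube

A *system* on $P\subseteq[n]$ is a triple $\Sigma=(T,B_2,B_3)$ with $T\subseteq P$ and $B_p\le\mathbb F_p^T$. A *fibre* is a nonempty subset of $\{0,1\}^P$ obtained by prescribing the coordinates outside $T$ and the values of all forms in $B_2$ and $B_3$. Let $\Omega(\Sigma)$ be the fibre containing $0$.

We *refine* a system by adding forms or by *freezing* coordinates, which means removing them from $T$ and restricting the forms. The fibres of a refinement partition each old fibre. Define
$$\operatorname{cost}_D\Sigma=|P\setminus T|+D(\dim B_2+\dim B_3).$$

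Call $\Sigma$ *$D$-regular* if every $q$-dimensional subspace of $B_2$ or $B_3$ has support of size at least $Dq$. Freezing the support of a violating subspace strictly lowers $\operatorname{cost}_D$. So every system has a $D$-regular refinement of no greater cost. A product of $D$-regular systems on disjoint coordinates is $D$-regular.

Let $D_0=\lceil C\log n\rceil$ for a sufficiently large absolute constant $C$.

**Lemma 9.** If $\Sigma$ is $D_0$-regular and $x\in\{0,1\}^T$ is uniform, every joint value of bases of $B_2,B_3$ has probability $(1\pm\frac12)/(|B_2||B_3|)$.

*Proof.* Let $|b|$ denote Hamming weight and put $\vartheta=(3/4)^{1/4}$. The Fourier coefficient at $(b,b')\in B_2\times B_3$ has modulus at most $\vartheta^{|b|+|b'|}$. By Tool 4, $B_p$ has disjoint information sets $I_1,\dots,I_{D_0}$. Hölder's inequality gives
$$\sum_{b\in B_p}\vartheta^{|b|}\le\prod_l\Big(\sum_{b\in B_p}\vartheta^{D_0|b_{I_l}|}\Big)^{1/D_0}\le(1+2\vartheta^{D_0})^n\le1.1 .$$
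So the nontrivial Fourier coefficients have total modulus below $1/2$. ∎

For a set $\Gamma$ of gates, let $\mathcal V_\Gamma$ be the space of functions $\sum_{j\in\Gamma}\phi_j(\ell_j(x))$ with $\phi_j:\mathbb Z_6\to\mathbb F_3$. It is translation invariant and has dimension at most $6|\Gamma|$.

**Lemma 10.** Let $|\Gamma|\le\Lambda$, and let $\Sigma$ be $D$-regular with $D=10\Lambda D_0$.

1. The dimension of $\mathcal V_\Gamma|_Y$ is the same for all fibres $Y$.
2. A function in $\mathcal V_\Gamma$ that is not identically zero on a fibre is nonzero on at least a fraction $\eta=\frac13(8\Lambda)^{-4}$ of it.

*Proof.* Add to $\Sigma$ the forms $\ell_j|_T$ modulo 2 and modulo 3, for $j\in\Gamma$. Make the enlarged system $D_0$-regular by repeatedly freezing supports of violating subspaces. Let $R$ be the set of newly frozen coordinates.

The size of $R$ is at most $D_0$ times the total dimension lost. For each prime, regularity of $\Sigma$ bounds the dimension lost by $\Lambda+|R|/D$. Thus $|R|\le2D_0(\Lambda+|R|/D)$, which gives $|R|<D$. Hence no nonzero form of $\Sigma$ is supported in $R$. So the forms of $\Sigma$ attain all their joint values on $\mathbb Z_6^{T\setminus R}$.

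Replace the uniform Boolean vector on $T\setminus R$ by a uniform element of $\mathbb Z_6^{T\setminus R}$. By Lemma 9, this changes the law of $(\ell_j(x))_{j\in\Gamma}$, conditioned on any fibre, by a factor of at most 3 at each point. After the replacement, the conditioned vector has the law of
$$z+\sum_{i\in R}x_i(e_i-z_i)+u .$$
Here the $x_i$ are fair bits, and $z_i\in\mathbb Z_6^{T\setminus R}$ agrees with the unit vector $e_i$ under the forms of $\Sigma$. The vector $u$ is independent and uniform on the common kernel of these forms in $\mathbb Z_6^{T\setminus R}$. Only the constant $z$ depends on the fibre.

The images of the fibres in $\mathbb Z_6^\Gamma$ are therefore translates of one another, which proves part 1. The law of $u$ is a limit of laws of random subset sums of repeated generators. Lemma 1, with weight $8\Lambda$, then proves part 2. ∎

## 6. Proof of Theorem A′

Suppose that $0$ is the only Boolean zero of $F$. Set
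$$r=\lceil6^9n^{1+\varepsilon}\rceil,\quad \Lambda=\lceil n^{3\varepsilon}\rceil,\quad D=10\Lambda D_0,\quad \lambda=r^{c_0/24},\quad \mu=r^{c_0/2}.$$
Call a quantity *negligible* if it is at most $r^{1-c_0/24}n^{O(\varepsilon)}$, with an absolute implied constant. We choose $\varepsilon$ so small that every negligible quantity below is at most $n^{1-\varepsilon}$. We then take $n$ large.

Form $M=\lceil C\log n\rceil$ *groups* of 17 disjoint *blocks* of coordinates, with $C$ a large absolute constant. Each block has size $\lfloor n/(17M)\rfloor$. Set any remaining coordinates to zero.

### Step 1. Stabilise the parity characters

For an $\mathbb F_2$-subspace $H$ of the cube, let $\psi(H)$ count the distinct restrictions of $1,\chi_1,\dots,\chi_s$ to $H$. On each block $i$, choose a system $\Sigma_i^0$ with $B_3=0$ minimising
$$\psi(\Omega(\Sigma))+\lambda\operatorname{cost}_{2D}\Sigma .$$
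This system is $2D$-regular and has cost at most $r/\lambda$. Put $H_i=\Omega(\Sigma_i^0)$. By minimality, the set $S_i$ of restricted characters is $2D\lambda$-stable on $H_i$.

A *class* in block $i$ consists of the gates with a given restricted character. A class with a nontrivial character is *small* if it has at most $n^{2\varepsilon}$ gates, and *large* otherwise. Each block has at most $n^{1-\varepsilon}$ large classes.

Let $\Gamma_j$ consist of $j$ and all gates sharing a small class with $j$ in some block. Then $|\Gamma_j|\le\Lambda$, and $j'\in\Gamma_j$ exactly when $j\in\Gamma_{j'}$. Write $\mathcal V_j=\mathcal V_{\Gamma_j}$.

### Step 2. Stabilise the local spaces

Choose a refinement $\Sigma_i$ of $\Sigma_i^0$ minimising
$$\sum_j\dim\big(\mathcal V_j|_{\Omega(\Sigma)}\big)+\mu\operatorname{cost}_D\Sigma .$$
Put $\Omega_i=\Omega(\Sigma_i)$. The system $\Sigma_i$ is $D$-regular. Its $\operatorname{cost}_D$ exceeds that of $\Sigma_i^0$ by at most $6\Lambda s/\mu$, so its cost is negligible.

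Suppose the refinement freezes $v$ further coordinates and adds $q$ dimensions of forms. By $2D$-regularity of $\Sigma_i^0$, the freezing removes at most $v/(2D)$ dimensions. The cost therefore rises by at least $v/2+Dq$. Lemma 9 gives
$$|\Omega_i|/|H_i|\ge2^{-1-v}3^{-q}\ge2^{-O(\Lambda r/\mu)}. \tag{3}$$

For a set $P$ of blocks, put $\Omega_P=\prod_{i\in P}\Omega_i$. Call a gate $j$ *deficient* on $U\subseteq\Omega_P$ if some function in $\mathcal V_j$ vanishes on $U$ but not on $\Omega_P$.

**Claim 1.** If $U$ has density at least $2^{-K}$ in $\Omega_P$, where $K=r^{1-c_0}$, then the number of deficient gates is negligible.

*Proof.* Maintain $D$-regular refinements $\Sigma_i'$ of the systems $\Sigma_i$, and a fibre $Y\subseteq\Omega_P$ of their product. Start with $Y=\Omega_P$.

Suppose some $\phi$ in some $\mathcal V_j$ vanishes on $U$ but not on $Y$. In each block, add the restrictions of the forms of $\Gamma_j$ modulo 2 and 3, and regularise. This raises each cost by at most $2\Lambda D$, and $\phi$ is constant on each new fibre.

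By Lemma 10(2), new fibres covering at least a fraction $\eta$ of $Y$ miss $U$. So we can replace $Y$ by a new fibre in which the density of $U$ is larger by a factor of at least $1/(1-\eta)$. The process stops after at most $K/\eta$ steps.

At the end, every deficient $j$ satisfies $\dim\mathcal V_j|_Y<\dim\mathcal V_j|_{\Omega_P}$. By Lemma 10(1), the same inequality holds with $Y$ replaced by the zero fibre $\prod_i\Omega(\Sigma_i')$.

Enlarge that product to $\Omega_P$ one factor at a time. By translation invariance of $\mathcal V_j$, some block $i$ satisfies
$$\dim\mathcal V_j|_{\Omega(\Sigma_i')}<\dim\mathcal V_j|_{\Omega_i}.$$
By minimality of $\Sigma_i$, this happens for at most $2\mu\Lambda DK/\eta$ gates in each block. The total is at most $r^{1-c_0/2}n^{O(\varepsilon)}$. ∎

### Step 3. Find bias

For each group $l$, sample $x_l$ uniformly from the product of its sets $\Omega_i$. Apply Corollary 2 to the function $z\mapsto F(\sum_l z_lx_l)$. It shows that $f$ always vanishes at the sum over some nonempty set of groups. Hence some nonempty union $P$ of groups satisfies $\Pr_{\Omega_P}[f=0]\ge2^{-M}$.

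On the other hand, Lemma 9 and the cost bound give $\Pr_{\Omega_P}[F=0]=1/|\Omega_P|\le2^{-\Omega(n/\log n)}$. Since
$$\Pr[F=0]=\tfrac13\Pr[f=0]+\tfrac16\sum_{a\in\{1,2,4,5\}}\mathbb E\,e_6(aF),$$
some $a$ with $3\nmid a$ satisfies $|\mathbb E_{\Omega_P}e_6(aF)|\ge2^{-M-2}=r^{-O(1)}$.

Number the blocks of one group in $P$ by $1,\dots,17$. Fix an eight-element set $I\subseteq[17]$. Apply Corollary 7 to the eight sets $\Omega_i$, $i\in I$, and the ninth set $\Omega_*=\Omega_{P\setminus I}$. We obtain sets $U_i\subseteq\Omega_i$, for $i\in I\cup\{*\}$, of density at least $2^{-r^{1-c_0}}$, such that
$$g\Big(\prod_{i\in I\cup\{*\}}\xi_i\Big)=0\quad\text{for all balanced measures }\xi_i\text{ on }U_i. \tag{4}$$

### Step 4. Construct masks

The form $\ell_j$ pushes a measure $\xi$ forward to
$$\xi^j\in\mathbb F_3[\mathbb Z_6]=\mathbb F_3[X]/\big((X^2-1)^3\big).$$
The contribution of gate $j$ to $g(\xi)$ is linear in $\xi^j$.

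Call a balanced measure $\xi$ *inactive* at $j$ if $\chi_j(\xi)=0$, and *active* otherwise. An inactive measure has $\xi^j$ divisible by $X^2-1$. Thus:
$$\text{a product with three factors inactive at }j\text{ has zero push-forward at }j. \tag{5}$$

Let $i\in I$. By (3), $U_i$ has density at least $2^{-r^{1-c_0/3}}$ in $H_i$. Let $N_i\le\mathbb F_3^{S_i}$ be the space of linear relations among the characters $S_i$ on $U_i$. By Lemma 8, its dimension is $O(D\lambda r^{1-c_0/12}\log r)$, which is negligible.

Among the coordinate functionals on $N_i$ indexed by small classes, choose a maximal independent set. Let $E_i$ be the corresponding set of classes. Call a gate *exceptional* if it lies in a class in $E_i$ for some $i\in I$. The number of exceptional gates is negligible. Let $g'$ be the sum of the terms of $g$ belonging to the other gates.

The vectors $(\chi(\xi))_{\chi\in S_i}$, for measures $\xi$ on $U_i$, form exactly $N_i^\perp$. So for each small class $b\notin E_i$, there is a measure $\xi_{i,b}$ on $U_i$ whose vector is 1 at $b$ and zero outside $E_i\cup\{b\}$. Fix one, and call it the *mask* in block $i$ of each gate in $b$.

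A mask is balanced, since its trivial-character coordinate is zero. Among non-exceptional gates, $\xi_{i,b}$ is active exactly at the gates in $b$. By (5):
$$\text{in a product containing three masks of }j,\text{ only gates in }\Gamma_j\text{ contribute to }g'. \tag{6}$$

Call a non-exceptional gate $j$ *essential* if $g'(\prod_i\xi_i)\ne0$ for some balanced measures $\xi_i$ on the nine sets $U_i$, at least six of which are masks of $j$.

**Claim 2.** The number of essential gates is negligible.

*Proof.* Fix a witnessing product for each essential gate. There are 28 choices of six mask positions, and each $\Gamma_j$ meets $\Gamma_{j'}$ for at most $\Lambda^2$ gates $j'$. So we can keep a fraction at least $1/(28\Lambda^2)$ of the essential gates, with the same six positions and pairwise disjoint sets $\Gamma_j$.

Split each witness as $L_jR_j$, where $L_j$ is the product of the masks in the first three of these positions. By (6), the matrix $\big(g'(L_jR_{j'})\big)_{j,j'}$ is diagonal, with nonzero diagonal entries.

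By (4), $g(L_jR_{j'})=0$ for all $j,j'$. The matrix is therefore minus the sum of the contributions of the exceptional gates. Each such contribution has rank at most 6. The claim follows. ∎

### Step 5. Return to the origin

Carry out the construction above for every eight-element set $I\subseteq[17]$. Call a gate *bad* if, for some $I$, it is exceptional, essential, or deficient on one of the nine sets. The number of bad gates is negligible.

Choose nonzero vectors $y_i\in\Omega_i$, for $i=1,\dots,17$ in turn, such that:

- $\ell_j(y_i)=0$ for every bad gate $j$;
- $\chi_j(y_i)=1$ for every gate $j$ in a large class of block $i$;
- $f(x+y_i)=0$ for every subset sum $x$ of $y_1,\dots,y_{i-1}$.

Membership in $\Omega_i$ and the first two conditions amount to $O(n^{1-\varepsilon})$ homogeneous linear equations. The third condition consists of at most $2^{16}$ equations, each satisfied at $y_i=0$ by induction. A block has $\Omega(n/\log n)$ coordinates, so Corollary 2 supplies $y_i$.

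Put $\zeta_i=\delta_{y_i}-\delta_0$, where $\delta_y$ is the point mass at $y$.

**Claim 3.** If $I'\subseteq[17]$ and $|I'|\ge9$, then $g(\prod_{i\in I'}\zeta_i)=0$.

*Proof.* Choose an eight-element set $I\subset I'$ and use the objects constructed for $I$. The measure $\zeta_*=\prod_{i\in I'\setminus I}\zeta_i$ is balanced and supported on $\Omega_*$. Exceptional gates are bad, so they contribute nothing. It suffices to prove the claim for $g'$.

For $i\in I$, identify each class with its character and write
$$\zeta_i=\sum_{b\text{ small},\ b\notin E_i}b(\zeta_i)\,\xi_{i,b}+\rho_i .$$
The remainder $\rho_i$ is balanced and supported on $\Omega_i$. It is inactive at every non-exceptional gate. For small classes this holds by construction, for large classes by the choice of $y_i$, and for the trivial class by balance.

Expand the product. Suppose a term with nonzero coefficient has nonzero value under $g'$, and let $j$ be a non-exceptional gate contributing to it. By (5), at least seven of its nine factors are active at $j$. So at least six are masks of $j$.

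The coefficients $\chi_j(\zeta_i)$ of these masks are nonzero, so $j$ is not bad. In particular, $j$ is not deficient on any of the nine sets $U_i$.

We may therefore replace each factor that is not a mask by a measure on the corresponding $U_i$ that agrees with it on $\mathcal V_j$. The replacement is balanced and has the same push-forward at every gate in $\Gamma_j$. By (6), the value under $g'$ is unchanged. Thus $j$ is essential and hence bad, a contradiction. ∎

Finally, consider $p(z)=g(\sum_iz_iy_i)$ on $\{0,1\}^{17}$. The coefficient of $\prod_{i\in I'}z_i$ in its multilinear expansion is $g(\prod_{i\in I'}\zeta_i)$. Claim 3 shows that $\deg p\le8$. Hence $1-p^2$ has degree at most 16, and
$$\sum_{z\in\{0,1\}^{17}}(-1)^{|z|}\big(1-p(z)^2\big)=0\quad\text{in }\mathbb F_3 .$$
The point $z=0$ contributes 1, so $p$ has a zero $z\ne0$. The Boolean vector $x=\sum_iz_iy_i$ is nonzero and satisfies $f(x)=g(x)=0$. This contradiction proves Theorems A′ and A. ∎

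## 7. Proof of Theorem C

As before, a circuit for AND gives a sum $F=\sum_jG_j(\ell_j)$ over $\mathbb Z_m$ whose only Boolean zero is $0$. Normalise so that $G_j(0)=0$. If the circuit has $W\ge n$ wires, then at least $n/2$ inputs have fan-out at most $k=2W/n$. Use only these inputs.

Any $q$ homogeneous linear equations modulo $m$ have a nonzero Boolean solution on any $C_m(q+1)$ variables. This is the standard bound on the Davenport constant [EK].

Let $y_1$ be a unit vector. Given $y_1,\dots,y_i$ of total weight $w$, choose a nonzero $y_{i+1}$ on $C_m(kw+1)$ fresh variables. Require $\ell_j(y_{i+1})=0$ for every bottom gate $j$ wired to a variable in the support of an earlier vector. We can construct $y_1,\dots,y_m$ unless $k^{m-1}=\Omega_m(n)$.

If the construction succeeds, each bottom form is nonzero on at most one $y_i$. Direct wires to the top gate contribute linearly. Therefore
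$$F\Big(\sum_{i\in I}y_i\Big)=\sum_{i\in I}F(y_i)\quad\text{for all }I\subseteq[m].$$
Among any $m$ residues modulo $m$, some nonempty subset sums to zero. This gives a second zero of $F$, a contradiction. Hence $W=\Omega_m(n^{1+1/(m-1)})$. ∎
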